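\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Hermitian Minkowski formulas, stable hypersurfaces, and the
isoperimetric problem in rank one symmetric spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dr}{\partial_r}
\newcommand{\tA}{\tilde A}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Real}{Re}
\renewcommand{\qedsymbol}{q.e.d.}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
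\maketitle
\begin{abstract}
We prove the Gromov--Ros conjecture: in the complex and quaternionic
hyperbolic spaces and in the octonionic hyperbolic plane, geodesic balls
are the only sets of least perimeter for their volume. More generally,
geodesic spheres are the only closed stable hypersurfaces of constant
mean curvature in these spaces. In $\CC P^n$ we show that geodesic balls
are isoperimetric up to the radius $\pi/2-O(n^{-1/2})$, which is optimal
apart from the constant.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction.}

In this paper we solve the isoperimetric problem in all rank one
symmetric spaces of non-compact type. We also solve it in complex
projective spaces for a range of relative volumes which does not depend
on the dimension.

We begin with the origin of the argument. Alesker \cite{alesker} proved
a hard Lefschetz theorem for even valuations and used it to classify the
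continuous valuations on $\CC^n$ invariant under translations and the
unitary group. The kinematic formulas whose existence he deduced were
computed by Bernig and Fu \cite{bernig-fu}, and in the curved spaces
$\CC P^n$ and $\CC H^n$ by Bernig, Fu, and Solanes \cite{bfs}. Much less
is known about {\itshape inequalities} between invariant valuations. In
$\CC^n$ some were found by Abardia and Wannerer \cite{abardia-wannerer}.
In the curved spaces already the first case, the sharp inequality between
the volume and the area of the boundary, is a well known problem.

By Theorem 2.1.1 of \cite{alesker}, for $n\geq2$ the invariant valuations
of degree $2n-2$ form a space of dimension two. On smooth domains it is
spanned by
$$\int_{\partial\Omega}\tr A\qquad\mbox{and}\qquad
\int_{\partial\Omega}\la AJ\nu,J\nu\ra ,$$
where $\nu$ is the unit normal, $A$ is the shape operator, and $J$ is the
complex structure (see \cite{ags}). Each of these integrals has its own
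Minkowski formula. In real space forms the first formula suffices to
show that stable hypersurfaces of constant mean curvature are spheres
\cite{bce}. That proof rests on the umbilicity of spheres, and geodesic
spheres in $\CC H^n$ have two different principal curvatures. We show
that the second formula makes up for this difference. When it is written
in terms of the curvature tensor, it applies over the quaternions and the
octonions as well.

Let $M=\KK H^n$ be a hyperbolic space over $\KK=\RR,\CC,\mathbb H$, or
$\mathbb O$ (in the last case $n=2$), of real dimension $N\geq3$. We write
$\Per$ for the perimeter in the sense of De Giorgi. Our main result is
the following.

\medskip
{\bf Theorem \ref{main}.} {\itshape Let $\Omega\subset M$ be a measurable
set of finite positive volume, and let $D$ be a geodesic ball of the same
volume. Then $\Per(\Omega)\geq\Per(D)$. Equality holds only if $\Omega$
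is a geodesic ball up to a null set.}
\medskip

In $\CC H^n$ with holomorphic sectional curvature $-4$ this reads
$$\Per(\Omega)^2\geq4n^2\Big(\vol(\Omega)^2+
\frac{\pi}{(n!)^{1/n}}\vol(\Omega)^{2-1/n}\Big).$$

For $\KK=\RR$ the theorem is classical. In the other cases it is known as
the Gromov--Ros conjecture (see \cite{gromov}, \cite{ros},
\cite{silini1}). These spaces have no totally geodesic hypersurfaces, so
the usual symmetrizations are not available. The closest earlier results
known to us concern sufficiently small volumes (Nardulli
\cite{nardulli}), sets with Hopf symmetry, and sets $C^1$-close to a ball
(Silini \cite{silini1}, \cite{silini2}).

We deduce Theorem \ref{main} from a classification of the hypersurfaces
which minimize area to second order among volume preserving deformations.
They are called stable. The precise definition, given in Subsection 2.1,
admits the singularities which isoperimetric boundaries might have.

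\medskip
{\bf Theorem \ref{stable}.} {\itshape Every stable hypersurface in $M$ is
contained in a geodesic sphere.}
\medskip

The central step of the proof does not use that the mean curvature is
constant. Hence it gives also the next statement, which for real space
forms is due to Harrell and Loss \cite{harrell-loss} and to El Soufi and
Ilias \cite{elsoufi-ilias}. Here and below $\Ric$ is the (constant) Ricci
curvature of a unit vector.

\medskip
{\bf Theorem \ref{eigen}.} {\itshape On a closed connected immersed
hypersurface in $M$ the second eigenvalue of $-\Delta-|A|^2-\Ric$ is at
most $0$. It equals $0$ exactly for geodesic spheres.}
\medskip

Theorem \ref{main} allows one to carry Kulikov's proof \cite{kulikov} of
the Lieb--Solovej conjecture from the disc to the unit ball of $\CC^n$.
The resulting sharp inequality for holomorphic functions is Corollary
\ref{wehrl}.

Now we turn to $\CC P^n$, $n\geq2$, normalized to have diameter $\pi/2$.
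The answer here must be different, since certain tubes around projective
subspaces are stable, while large geodesic spheres are not \cite{bce}.

\medskip
{\bf Theorem \ref{cpstable}.} {\itshape A stable hypersurface in $\CC P^n$
with mean curvature $H=\tr A>\sqrt{120n}$ is contained in a geodesic
sphere, and its normal points away from the center.}

\medskip
{\bf Theorem \ref{cpiso}.} {\itshape For every volume not exceeding
$e^{-44}\vol(\CC P^n)$, geodesic balls are the only isoperimetric regions
in $\CC P^n$. In particular a ball of radius $r$ is isoperimetric if
$\cos^2r\geq44/n$.}
\medskip

In both theorems the dependence on $n$ is the right one. Indeed by
\cite{bce} a geodesic sphere is unstable if $\cos^2r<1/(2n+2)$, and for
$n\geq3$ there is a stable tube around $\CC P^1$ with $H^2=4(2n-3)/5$. The
constants $120$ and $44$ have not been optimized. We do not determine the
isoperimetric regions of $\CC P^n$ for all volumes, and we do not treat
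the other projective spaces. Stable hypersurfaces of $\CC P^n$ were
studied under additional curvature or symmetry assumptions by Battaglia,
Monti, and Righini \cite{bmr}. For real projective spaces see do Carmo,
Ritor\'e, and Ros \cite{crr} and Viana \cite{viana}; our test functions
in Section 3 are complex versions of theirs.

Section 1 contains the two Minkowski formulas and the pointwise identity
which follows from them. In Section 2 we apply this identity to
hyperbolic spaces. Section 3, which uses only Subsection 2.1, is devoted
to $\CC P^n$.

\section{Minkowski formulas in hyperbolic spaces.}
In Subsection 1.1 we describe the $\KK$-structure of $M$ by a parallel
tensor. In Subsection 1.2 we use it to compute the divergences of two
vector fields on a hypersurface.

\subsection{The tensor $P$.}
Put $k=\dim_\RR\KK-1\in\{0,1,3,7\}$. We recall two standard facts (see
\cite{besse}, Ch. 3, for the compact duals, and \cite{gwz} for octonionic
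lines).

First, every unit tangent vector $v$ lies in a unique $\KK$-line $\KK v$,
of real dimension $k+1$. After a rescaling of the metric the Jacobi
operator $R(\cdot,v)v$ equals $-4$ on $\KK v\cap v^\perp$ and $-1$ on
$(\KK v)^\perp$. Thus
$$\Ric=-(N-1+3k).$$

Second, the orthogonal projection of one $\KK$-line to another multiplies
all lengths by the same factor. Indeed the isotropy group is transitive
on lines, so the second line may be taken to be the first coordinate
axis, and the claim follows from the multiplicativity of the norm of
$\KK$.

For an arbitrary tangent vector $v$ define the symmetric operator
$$P(v)=-\tfrac13\big(R(\cdot,v)v+|v|^2I-v\otimes v\big).$$
For $|v|=1$ it is the orthogonal projection onto $\KK v\cap v^\perp$; in
the complex case $P(v)=Jv\otimes Jv$. It is quadratic in $v$. Let $P(u,v)$
be the symmetric bilinear map with $P(v,v)=P(v)$. Since $M$ is a symmetric
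space, $P$ is parallel. Polarization of the identities
$\la P(v)e,e\ra=\la P(e)v,v\ra$ and $P(v)v=0$ gives
\begin{equation}\label{sym}
\la P(u,v)e,e\ra=\la P(e)u,v\ra,\qquad 2P(u,e)e=-P(e)u .
\end{equation}
All norms and scalar products of operators are Hilbert--Schmidt ones.

\begin{lemma}\label{algebra}
Let $u,v$ be unit vectors. Put $a=\la u,v\ra^2$ and
$b=\la P(u)v,v\ra=\la P(v)u,u\ra$. Let $B$ be the symmetric operator on
$u^\perp$ whose quadratic form is the restriction of that of $P(u,v)$. Then
$$\tr\big(P(u)P(v)\big)=ka+(k-1)b,\qquad \tr B=k\la u,v\ra,\qquad
|B|^2=\tfrac k2(1+a-b).$$
\end{lemma}
\begin{proof}
Let $\Pi_u=P(u)+u\otimes u$ be the projection onto $\KK u$. Then
$|\Pi_uv|^2=|\Pi_vu|^2=a+b$, and the second fact above gives
$\tr(\Pi_u\Pi_v)=(k+1)(a+b)$. Therefore
$$\tr(P(u)P(v))=(k+1)(a+b)-2(a+b)+a ,$$
which is the first formula.

Since $\tr P(v)=k|v|^2$ for all $v$, we have $\tr P(u,v)=k\la u,v\ra$. By
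(\ref{sym}) the vector $P(u,v)u=-\frac12P(u)v$ is orthogonal to $u$, and
its squared length is $b/4$. This proves the second formula and shows that
$|B|^2=|P(u,v)|^2-b/2$. Finally compare the coefficients of $\lambda^2$ in
$|P(u+\lambda v)|^2=k|u+\lambda v|^4$. We get
$$4|P(u,v)|^2+2\tr(P(u)P(v))=k(2+4a),$$
and the third formula follows.
\end{proof}

\subsection{The divergence identity.}
Fix $o\in M$. Let $r$ be the distance from $o$ and $\dr$ its gradient. Put
$c=\coth r$ and $t=\tanh r$, so that $ct=1$. Along a geodesic from $o$ the
Jacobi fields vanishing at $o$ grow like $\sinh r\cosh r$ in
$\KK\dr\cap\dr^\perp$, and like $\sinh r$ in $(\KK\dr)^\perp$. Hence
\begin{equation}\label{hess}
\nabla^2r=c\,(I-\dr\otimes\dr)+t\,P(\dr).
\end{equation}

Let $\Sigma$ be any immersed hypersurface, $\nu$ a local unit normal,
$Ae=\nabla_e\nu$, and $H=\tr A$. Away from $o$ let $a,b,B$ be as in Lemma
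\ref{algebra} for $u=\nu$, $v=\dr$, and put
$$\tau=1-a=|\nabla^\Sigma r|^2 .$$
Consider the vector fields
$$X_1=c\sinh^2r\cdot\nabla^\Sigma r,\qquad X_2=t\sinh^2r\cdot P(\nu)\dr .$$
They are tangent to $\Sigma$ and do not depend on the sign of $\nu$. They
are smooth also at $o$, because $\sinh r\,\dr=\nabla\cosh r$ is smooth.

The next lemma gives the two Minkowski formulas in local form. For
$\KK=\CC$, formulas of the second kind were used by Miquel \cite{miquel}
and by Martino and Tralli \cite{martino-tralli}.

\begin{lemma}\label{minkowski}
The divergences of $X_1$ and $X_2$ on $\Sigma$ are given by
\begin{align*}
\frac{\dv X_1}{\sinh^2r}&=(N-1)c^2+k+\tau-b-c\la\nu,\dr\ra H,\\
\frac{\dv X_2}{\sinh^2r}&=k+kt^2(1-\tau)+\big(2+(k-2)t^2\big)b-t\la A,B\ra .
\end{align*}
\end{lemma}
\begin{proof}
Taking the trace of (\ref{hess}) over $T\Sigma$ we find
$$\dv\nabla^\Sigma r=c(N-1-\tau)+t(k-b)-\la\nu,\dr\ra H .$$
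Together with $(c\sinh^2r)'=(c^2+1)\sinh^2r$ this gives the first formula.

Let $e_i$ be an orthonormal basis of $T\Sigma$ with $Ae_i=\kappa_ie_i$.
Since $P$ is parallel and $P(\nu)\nu=0$,
$$\dv(P(\nu)\dr)=\tr\big(P(\nu)\nabla^2r\big)
+2\sum_i\kappa_i\la P(\nu,e_i)\dr,e_i\ra .$$
By (\ref{sym}),
$$2\la P(\nu,e_i)\dr,e_i\ra=-\la\dr,P(e_i)\nu\ra=-\la Be_i,e_i\ra .$$
Using (\ref{hess}) and Lemma \ref{algebra} we obtain
$$\dv(P(\nu)\dr)=c(k-b)+t\big(ka+(k-1)b\big)-\la A,B\ra .$$
It remains to note that $(t\sinh^2r)'=(3-t^2)\sinh^2r$ and
$\la P(\nu)\dr,\dr\ra=b$.
\end{proof}

In the sum of the two formulas the shape operator appears only through its
scalar product with
$$A_0=c\la\nu,\dr\ra I+tB .$$
On a sphere centered at $o$ one has $A=A_0$. This suggests completing the
square $|A-A_0|^2$. We compare the result with the energy of the smooth map
$$f_o:M\to T_oM,\qquad f_o(\exp_o(r\theta))=\sinh r\cdot\theta
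\quad(|\theta|=1).$$

\begin{proposition}\label{identity}
On $\Sigma\setminus\{o\}$ one has
\begin{multline*}
(|A|^2+\Ric)|f_o|^2-|\nabla^\Sigma f_o|^2+2\dv(X_1+X_2)\\
=\sinh^2r\,\big(|A-A_0|^2+W\big),
\end{multline*}
where
$$W=\big((N-1)c^2+2k+1-\tfrac32kt^2\big)\tau
+\big(1+(\tfrac52k-3)t^2\big)b .$$
The right hand side is at least $(N-1)\tau$.
\end{proposition}
\begin{proof}
Put $\gamma=(N-1)c^2+2k+kt^2$. By Lemmas \ref{minkowski} and \ref{algebra},
\begin{align*}
\la A,A_0\ra+\frac{\dv(X_1+X_2)}{\sinh^2r}
&=\gamma+(1-kt^2)\tau+\big(1+(k-2)t^2\big)b,\\
|A_0|^2&=\gamma-\big((N-1)c^2+2k+\tfrac12kt^2\big)\tau-\tfrac12kt^2b .
\end{align*}
Since $|A|^2=|A-A_0|^2+2\la A,A_0\ra-|A_0|^2$, it follows that
\begin{multline}\label{square}
|A|^2+\frac{2\dv(X_1+X_2)}{\sinh^2r}=|A-A_0|^2+\gamma\\
+\big((N-1)c^2+2k+2-\tfrac32kt^2\big)\tau+\big(2+(\tfrac52k-4)t^2\big)b .
\end{multline}

The differential of $f_o$ takes the subspaces $\RR\dr$,
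$\KK\dr\cap\dr^\perp$, $(\KK\dr)^\perp$ to mutually orthogonal subspaces.
It multiplies lengths in them by $\cosh r$, $1/\cosh r$, $1$ respectively.
The components of $\nu$ in these subspaces have squared lengths $1-\tau$,
$b$, $\tau-b$. Therefore
$$|\nabla^\Sigma f_o|^2=\tau\cosh^2r+\frac{k-b}{\cosh^2r}+(N-1-k-\tau+b).$$
As $\gamma+\Ric=(N-1)(c^2-1)-k(1-t^2)$, this can be written as
\begin{equation}\label{energy}
\frac{|\nabla^\Sigma f_o|^2}{\sinh^2r}-\Ric=\gamma+\tau+(1-t^2)b .
\end{equation}
Subtracting (\ref{energy}) from (\ref{square}) we get the identity.

Since $t<1$, the coefficient of $\tau$ in $W$ exceeds $(N-1)c^2$. The
coefficient of $b$ is positive if $k\geq1$, and $b=0$ if $k=0$. Thus
$W\sinh^2r\geq(N-1)\tau\cosh^2r$.
\end{proof}

\section{The isoperimetric problem in hyperbolic spaces.}
In Subsection 2.1 we collect the known facts on isoperimetric regions
which we need. The main theorems are proved in Subsection 2.2, and
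Subsection 2.3 contains an application to complex analysis.

\subsection{Stable hypersurfaces.}
In this subsection the ambient space, of dimension $N$, is either
$\KK H^n$ or $\CC P^n$. For a function $f$ on a hypersurface $\Sigma$ put
$$Q(f)=\int_\Sigma\big(|\nabla^\Sigma f|^2-(|A|^2+\Ric)f^2\big).$$
If $f$ takes values in a Euclidean space, $Q(f)$ denotes the sum over its
coordinates.

\medskip
{\bf Definition.} {\itshape A non-empty smooth immersed hypersurface
$\Sigma$ without boundary, equipped with a unit normal, is called stable
if the following conditions hold.

a) It is bounded and has finite area and constant mean curvature.

b) $Q(f)\geq0$ for all compactly supported Lipschitz functions $f$ with
$\int_\Sigma f=0$.

c) There are compactly supported Lipschitz functions $0\leq\chi_j\leq1$
such that $\chi_j\to1$ pointwise and $\int_\Sigma|\nabla\chi_j|^2\to0$.}
\medskip

For closed $\Sigma$ condition c) is trivial, and this is the usual notion
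from \cite{bce}.

An {\itshape isoperimetric region} is a set of least perimeter among the
sets of its volume. We use the following results of geometric measure
theory (see \cite{morgan-book}, Ch. 13, \cite{morgan}, \cite{ritore}). In
a homogeneous Riemannian manifold isoperimetric regions exist for every
positive volume less than the total one. After a change on a null set,
each of them is open and bounded. Its boundary is the closure of a smooth
embedded hypersurface $\Sigma$ satisfying a) and b). The singular set
$\overline\Sigma\setminus\Sigma$ is compact and has Hausdorff dimension at
most $N-8$. The area of $\Sigma$ inside a ball of radius $\rho$ is at most
a constant times $\rho^{N-1}$.

Such a hypersurface satisfies c) as well, by a standard argument
\cite{sternberg-zumbrun}. Cover the singular set by finitely many balls
centered on it, with radii $\rho_i<1/j$ and $\sum\rho_i^{N-3}<1/j$. For
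each ball take a $\rho_i^{-1}$-Lipschitz function with values in $[0,1]$
which vanishes on it and equals $1$ outside the doubled ball. Let $\chi_j$
be the minimum of these functions. Thus {\itshape the regular part of the
boundary of an isoperimetric region is stable.}

\begin{lemma}\label{cutoff}
Let $\Sigma$ be stable. Then

(i) $|A|\in L^2(\Sigma)$;

(ii) $Q(f)\geq0$ for every bounded smooth $f$ with $\nabla f\in L^2$ and
$\int_\Sigma f=0$;

(iii) $\int_\Sigma\dv X=0$ for every smooth tangent field $X\in L^2$ with
$\dv X\in L^1$.
\end{lemma}
\begin{proof}
Fix $\eta\in C_c^\infty(\Sigma)$ with integral $1$. The functions
$g_j=\chi_j-(\int\chi_j)\eta$ are bounded in $W^{1,2}$, so by b) the
integrals $\int|A|^2g_j^2$ are bounded. By Fatou's lemma $|A|^2$ is
integrable outside the compact support of $\eta$. This proves (i). For
(ii) apply b) to $\chi_jf-(\int\chi_jf)\eta$. These functions are uniformly
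bounded and converge to $f$ pointwise and in $W^{1,2}$, so by (i) one can
pass to the limit. For (iii) pass to the limit in
$\int\chi_j\dv X=-\int\la\nabla\chi_j,X\ra$.
\end{proof}

\subsection{Proofs of the main results.}
We return to $M=\KK H^n$. We will use the coordinates of $f_o$ as test
functions, with $o$ a center of mass. This device is familiar from
eigenvalue estimates; for hypersurfaces of rank one spaces see
\cite{santhanam}.

Let $\mu$ be a non-zero finite positive measure on $M$ with bounded
support. The function $o\mapsto\int\cosh d(o,x)\,d\mu(x)$ is smooth and
tends to infinity at infinity, and its gradient is $-\int f_o\,d\mu$. Hence
at its minimum point
\begin{equation}\label{center}
\int f_o\,d\mu=0 .
\end{equation}

\begin{theorem}\label{stable}
Every stable hypersurface in $M$ is contained in a geodesic sphere.
\end{theorem}
\begin{proof}
Choose $o$ satisfying (\ref{center}) for the area measure of $\Sigma$.
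Since $\Sigma$ is bounded, $f_o$ and its gradient are bounded on it. Hence
$Q(f_o)\geq0$ by Lemma \ref{cutoff}(ii). The fields $X_1,X_2$ are bounded,
and by Lemma \ref{minkowski} their divergences are $O(1+|A|)$. So Lemma
\ref{cutoff}(iii) applies to them. Integrating Proposition \ref{identity}
we get
\begin{equation}\label{negative}
Q(f_o)\leq-(N-1)\int_\Sigma|\nabla^\Sigma r|^2 .
\end{equation}
It follows that $r$ is locally constant on $\Sigma$. Thus every component
of $\Sigma$ lies in a sphere centered at $o$, and its mean curvature is
$$H=\pm\big((N-1-k)\coth r+2k\coth2r\big).$$
The expression in brackets is positive and strictly decreasing. Since $H$
is the same on all components, so is $r$.
\end{proof}

\begin{theorem}\label{main}
Let $\Omega\subset M$ be a measurable set of finite positive volume, and
let $D$ be a geodesic ball of the same volume. Then
$\Per(\Omega)\geq\Per(D)$. Equality holds only if $\Omega$ is a geodesic
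ball up to a null set.
\end{theorem}
\begin{proof}
Isoperimetric regions exist for all volumes, so it suffices to show that
each of them is a ball. By Subsection 2.1 and Theorem \ref{stable} such a
region is a bounded open set whose boundary lies in a geodesic sphere. Up
to a null set it is therefore a union of components of the complement of
this sphere. The only bounded component is the ball.
\end{proof}

\begin{theorem}\label{eigen}
On a closed connected immersed hypersurface $\Sigma$ in $M$ the second
eigenvalue $\lambda_2$ of $-\Delta-|A|^2-\Ric$ is at most $0$. It equals
$0$ exactly for geodesic spheres.
\end{theorem}
\begin{proof}
Apply (\ref{center}) to the area measure multiplied by the positive first
eigenfunction. Then $\lambda_2\int|f_o|^2\leq Q(f_o)$. Inequality
(\ref{negative}) holds on every closed hypersurface, so $\lambda_2\leq0$.
If $\lambda_2=0$, then $r$ is constant and $\Sigma$ covers a geodesic
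sphere. The covering is trivial since $N\geq3$. Conversely, geodesic spheres
are stable by Theorem \ref{main}. So on them $Q$ is non-negative on a
subspace of codimension one, and $\lambda_2\geq0$.
\end{proof}

\subsection{An inequality for holomorphic functions.}
Realize $\CC H^n$ as the unit ball of $\CC^n$, with $|z|=\tanh r$. The
volume form is $(1-|z|^2)^{-n-1}$ times the Lebesgue measure. The proof
below is Kulikov's \cite{kulikov}, who treated $n=1$. For $n>1$ results of
this kind were obtained by Li and Su \cite{li-su} under the assumption
that balls are isoperimetric.

\begin{corollary}\label{wehrl}
Let $p>0$, $\alpha>n$, and $u_0=(1-|z|^2)^\alpha$. Let $u=|h|^pu_0$, where
$h$ is holomorphic in the ball and $\int u\,d\vol=\int u_0\,d\vol$. Then
$$\int G(u)\,d\vol\leq\int G(u_0)\,d\vol$$
for every continuous convex $G:[0,\infty)\to\RR$ with $G(0)=0$ for which
both integrals converge.
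\end{corollary}
\begin{proof}
The class of functions $|h|^pu_0$ is invariant under the automorphisms of
the ball. So by the mean value inequality $u(z)$ is at most a constant
times the integral of $u$ over the geodesic unit ball about $z$. Hence $u$
tends to $0$ at infinity. Let $\mu(s)=\vol\{u>s\}$, and for $0<s<\max u$
let $r(s)$ be the radius of a ball of volume $\mu(s)$. The perimeter of
that ball is $2n\mu\coth r$.

Where $u>0$ we have $\Delta\log u=-4n\alpha$. By the divergence theorem
$\int_{u=s}|\nabla u|=4n\alpha s\mu(s)$ for regular values $s$. The coarea
formula, the Cauchy--Schwarz inequality, and Theorem \ref{main} give, for
almost all $s$,
$$(2n\mu\coth r)^2\leq4n\alpha s\mu\cdot(-\mu').$$
Since $\mu'=2n\mu\coth r\cdot r'$ and $r$ is monotone, the function
$s\cosh^{2\alpha}r(s)$ does not increase. For $u_0$, with distribution
function $\mu_0$, it is identically $1$. Thus there is $s_*>0$ such that
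$\mu\geq\mu_0$ for $s<s_*$ and $\mu\leq\mu_0$ for $s>s_*$. As
$\int(\mu-\mu_0)ds=0$, the difference of the two sides equals
$\int_0^\infty(G'(s)-G'(s_*))(\mu-\mu_0)\,ds$, where $G'$ is the right
derivative. The integrand is non-positive.
\end{proof}

\section{Complex projective spaces.}
In $\CC P^n$ the function $\tanh r$ is replaced by the unbounded function
$-\tan r$, and the analogue of $W$ changes sign. We use instead test
functions which do not refer to a center. Subsection 3.1 expresses $Q$ on
them through certain matrices of moments. In Subsection 3.2 we show that
the signature of one of these matrices detects geodesic spheres. Subsection
3.3 treats isoperimetric regions.

Throughout this section $n\geq2$ and $m=2n$. The metric is the one for which
the Hopf map $S^{2n+1}\to\CC P^n$ is a Riemannian submersion, so that
$\Ric=m+2$.

\subsection{Matrices of moments.}
Let $\Sigma$ be stable, and let $\tilde\Sigma$ be its $m$-dimensional lift to
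$S^{2n+1}$. We regard the position $x$ and the unit normal $\nu$ of
$\tilde\Sigma$ as column vectors in $\CC^{n+1}$. Then $x^*\nu=0$, and $ix$,
$i\nu$ are tangent to $\tilde\Sigma$. The shape operator $\tA=d\nu$ satisfies
$\tA(ix)=i\nu$, and its quadratic form on horizontal vectors is that of $A$.
Hence $\tr\tA=H$ and $|A|^2+\Ric=|\tA|^2+m$. As on any hypersurface of
constant mean curvature in a sphere,
\begin{equation}\label{laplace}
\Delta x=-mx-H\nu,\qquad\Delta\nu=-|\tA|^2\nu-Hx .
\end{equation}

We identify functions on $\Sigma$ with $S^1$-invariant functions on
$\tilde\Sigma$ and denote their averages by $\EE$. From now on we divide $Q$
by the area of $\Sigma$. Put
$$F=\nu x^*,\qquad\Pi=xx^*+\nu\nu^*,$$
$$T=\EE F,\qquad U=\EE(xx^*),\qquad V=\EE(\nu\nu^*),\qquad S=\EE\Pi=U+V.$$
Since $\Pi$ is an orthogonal projection of rank two, $0\leq S\leq I$ and
$\tr S=2$. Also $\tr T=0$ and $\tr U=1$. Define $w$ by
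$$\tA(i\nu)=i(x+w).$$
The vector $\tA(i\nu)$ is orthogonal to $x$, and its scalar product with $ix$
equals $1$. Therefore $x^*w=0$.

\begin{lemma}\label{moments}
(i) The matrix $T$ is Hermitian, and $HT=2I-(m+1)U-V$.

(ii) Let $e$ be a unit vector with $Te=-\theta e$. Put $p=e^*Ue$,
$y=e^*Ve$, and $\zeta=H\theta$. Then
\begin{equation}\label{onevector}
2y+\zeta(1+2y-2p)+\zeta^2/m\leq3m\theta^2 .
\end{equation}

(iii) If $T$ is invertible and $C=-T^{-1}S$, then
\begin{equation}\label{matrix}
H\tr(ST^{-1}S)+2\,\EE|w+2x+C^*\nu|^2\leq0 .
\end{equation}
\end{lemma}
\begin{proof}
All vector fields to which we apply the divergence theorem are
$S^1$-invariant and of size $O(1+|A|)$, with divergence $O(1+|A|^2)$. So
Lemma \ref{cutoff} justifies the integrations by parts.

Let $e_j$ be a real orthonormal basis of $T\tilde\Sigma$, and put
$\cA=\sum_j(\tA e_j)e_j^*$. Choosing an eigenbasis one sees that $\cA$ is
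Hermitian. Since the $e_j$ together with $x,\nu$ form a real orthonormal
basis of $\CC^{n+1}$, we have $\sum_je_je_j^*=2I-\Pi$. By (\ref{laplace}),
$$\dv(\nu\nabla x^*)=\cA-mF-H\nu\nu^*,\qquad
\dv(x\nabla x^*)=2I-\Pi-mxx^*-HF^* .$$
The first identity gives
\begin{equation}\label{meanA}
\EE\cA=mT+HV,
\end{equation}
so $T$ is Hermitian. The second one then gives (i).

The field $i\nu$ has zero divergence, as one sees in an eigenbasis of $\tA$.
The derivatives of $F$ and of $\nu\nu^*$ along it are
$i(xx^*+wx^*-\nu\nu^*)$ and $i(x+w)\nu^*-i\nu(x+w)^*$. Their averages vanish.
Thus
\begin{equation}\label{meanw}
\EE(wx^*)=V-U,\qquad\mbox{and}\quad\EE(\nu w^*)\mbox{ is Hermitian.}
\end{equation}
Next, $\cA x=-i\tA(ix)=\nu$ and $\cA\nu=-i\tA(i\nu)=x+w$, whence
\begin{equation}\label{products}
F^*\cA=xx^*+xw^*,\qquad\Pi\cA=F^*+F+\nu w^* .
\end{equation}
Let $L=\Delta+|\tA|^2+m$. The bilinear form of $Q$ on matrix valued functions
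is $Q(\Phi,\Psi)=-\Real\EE\tr(\Phi^*L\Psi)$, and (\ref{laplace}) gives
$LF=2\cA-H\Pi$. By (\ref{meanw}) and (\ref{products}), for every constant
matrix $C$,
\begin{align}
Q(FC)&=\tr\big(C^*(HT-2V)C\big),\label{qf}\\
Q(\Pi,FC)&=\Real\tr\big((HS-4T)C\big)-2\Real\EE(w^*C^*\nu).\label{qpf}
\end{align}
In the last term we replaced $C$ by $C^*$, which is allowed by the second
statement of (\ref{meanw}). Formula (\ref{qf}) holds also for a column $C$.

To prove (ii), take the function $Fe-Te$, whose average is zero. By
(\ref{meanA}),
$$\EE\big((|\tA|^2+m)F\big)=\EE(LF)=2mT+H(V-U).$$
Together with (\ref{qf}) this yields
$$0\leq Q(Fe-Te)=-\zeta-2y+4m\theta^2-2\zeta(y-p)
-\theta^2\,\EE(|\tA|^2+m).$$
Since $|\tA|^2\geq H^2/m$, we obtain (\ref{onevector}).

To prove (iii), we first compute
\begin{align*}
|\nabla\Pi|^2&=2\sum_j\big(|(I-\Pi)e_j|^2+|(I-\Pi)\tA e_j|^2\big)\\
&=2(m-2)+2\big(|\tA|^2-|\tA(ix)|^2-|\tA(i\nu)|^2\big).
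\end{align*}
As $|\Pi|^2=2$, it follows that $Q(\Pi)=-8-2\EE|w|^2$. Note that
$\tr(C^*VC)=\EE|C^*\nu|^2$ and $\Real\tr(TC)=\Real\EE(x^*C^*\nu)$. Adding
(\ref{qf}) and twice (\ref{qpf}), and using $x^*w=0$, we get
$$Q(\Pi+FC)=H\big(2\Real\tr(SC)+\tr(C^*TC)\big)-2\,\EE|w+2x+C^*\nu|^2 .$$
For $C=-T^{-1}S$ the average of $\Pi+FC$ is zero. So the left hand side is
non-negative, and this is (\ref{matrix}).
\end{proof}

\subsection{Stable hypersurfaces of large mean curvature.}
In the next two propositions $\Sigma$ is stable and $H>0$.

\begin{proposition}\label{signature}
If $T$ has one negative and $n$ positive eigenvalues, then $\Sigma$ lies in a
geodesic sphere, and $\nu$ points away from its center.
\end{proposition}
\begin{proof}
Choose unitary coordinates in which
$T=\mathrm{diag}(-\theta,t_1,\dots,t_n)$ with $t_i>0$. Then $\theta=\sum t_i$.
Let $s_0,\dots,s_n$ be the diagonal entries of $S$. We have
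$(S^2)_{00}\leq s_0\leq1$ and $(S^2)_{ii}\geq s_i^2$. By the Cauchy--Schwarz
inequality,
$$\tr(ST^{-1}S)\geq-\frac{s_0}{\theta}+\sum_{i=1}^n\frac{s_i^2}{t_i}
\geq\frac{(2-s_0)^2-s_0}{\theta}\geq0 .$$
By (\ref{matrix}) all these inequalities are equalities, and
$w+2x+C^*\nu=0$. Hence $s_0=1$, the matrix $S$ is diagonal, and
$s_i=t_i/\theta$ for $i\geq1$. Thus
$C=\theta^{-1}\mathrm{diag}(1,-1,\dots,-1)$.

The function $\Pi_{00}$ is at most $1$ and has average $s_0=1$. Moreover
$x^*C^*\nu=-2$ and $x^*\nu=0$. Therefore at every point
$$|x_0|^2+|\nu_0|^2=1,\qquad\bar x_0\nu_0=-\theta .$$
So $|x_0|$ takes at most two values, which lie in $(0,1)$. Write
$|x_0|=\cos r$, where $r$ is the distance from $[1:0:\dots:0]$. Then $r$ is
locally constant on $\Sigma$. Since $\bar x_0\nu_0<0$, the normal points in
the direction of increasing $r$, and $H=(m-1)\cot r-\tan r$. This determines
$r$.
\end{proof}

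\begin{proposition}\label{two}
If $T$ has at least two non-positive eigenvalues, counted with multiplicity,
then $H^2\leq60m$.
\end{proposition}
\begin{proof}
Take two orthonormal eigenvectors with non-positive eigenvalues. For either
of them, in the notation of Lemma \ref{moments}(ii), we have $\theta\geq0$.
The Cauchy--Schwarz inequality and Lemma \ref{moments}(i) give
\begin{equation}\label{relations}
\theta^2\leq py,\qquad mp=\zeta+g,\qquad\mbox{where }g=2-p-y\in[1,2].
\end{equation}
If $\theta=0$, then $y=0$ by (\ref{onevector}), that is $e^*\nu\equiv0$. Then
$e^*x\equiv0$ by (\ref{laplace}), so $p=0$, contrary to (\ref{relations}).
Thus $\theta$, $\zeta$, and $y$ are positive.

One of the two vectors has $p\leq1/2$. For it (\ref{onevector}) gives
$H^2=\zeta^2/\theta^2\leq3m^2$. This settles the case $m\leq20$.

Let $m\geq22$. Put $\lambda=H/m$ and $\rho=\zeta/m=\lambda\theta$. The vector
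$\nu-\lambda x$ has squared length $1+\lambda^2$. So one of our two
eigenvectors satisfies $\EE|e^*(\nu-\lambda x)|^2\leq(1+\lambda^2)/2$, that is
\begin{equation}\label{choice}
y+2\rho\leq\tfrac12+\tfrac12\lambda^2(1-2p).
\end{equation}
We work with this vector. By (\ref{onevector}) we have
$\zeta(1-2p)\leq3m\theta^2$, which means $\lambda^2(1-2p)\leq3\rho$. Hence
$y+\rho/2\leq1/2$. Also $\rho\leq1/2$: for $p\leq1/2$ this follows from
$\rho\leq p$, and for $p>1/2$ from (\ref{choice}). Consequently
$y+\rho\leq3/4$, and
$$\delta:=1-y-\rho-\frac{2g}m\geq\frac14-\frac4m\geq\frac3{44}.$$
Substituting $p=\rho+g/m$ into (\ref{onevector}) and using (\ref{relations})
we get
$$2y+\zeta(\delta+3y)\leq3m\theta^2\leq3y(\zeta+g).$$
Comparison of the outer terms gives $\zeta\delta\leq4y$. The left inequality
gives $\zeta y\leq m\theta^2$. Therefore
$$H^2=\frac{\zeta^2}{\theta^2}\leq\frac{m\zeta}{y}\leq\frac{4m}{\delta}<60m ,$$
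as claimed.
\end{proof}

\begin{theorem}\label{cpstable}
A stable hypersurface in $\CC P^n$ with $H>\sqrt{120n}$ is contained in a
geodesic sphere, and its normal points away from the center.
\end{theorem}
\begin{proof}
By Proposition \ref{two}, $T$ has at least $n$ positive eigenvalues. Since
$\tr T=0$, the remaining one is negative, and Proposition \ref{signature}
applies.
\end{proof}

\subsection{Isoperimetric balls.}
\begin{theorem}\label{cpiso}
For every volume not exceeding $e^{-44}\vol(\CC P^n)$, geodesic balls are the
only isoperimetric regions in $\CC P^n$. In particular a ball of radius $r$
is isoperimetric if $\cos^2r\geq44/n$.
\end{theorem}
\begin{proof}
We divide all volumes and perimeters by $\vol(\CC P^n)$. Let $\Omega$ be an
isoperimetric region of volume $0<v\leq e^{-44}$, and let $H$ be the mean
curvature of its boundary for the outer normal. If $H>\sqrt{60m}$, then
$\Omega$ is a ball by Theorem \ref{cpstable}. Assume that $H\leq\sqrt{60m}$.

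A ball of radius $r$ has volume $\sin^{2n}r$ and perimeter
$2n\sin^{2n}r\cot r$. Since $n(v^{-1/n}-1)$ decreases in $n$ and $n\geq2$,
comparison with a ball gives
$$\Per(\Omega)\leq2nv\sqrt{v^{-1/n}-1}\leq2\sqrt m\,v^{3/4}.$$
On the other hand, we argue as in the proof of the L\'evy--Gromov inequality
(\cite{gromov}, Appendix C). Every point outside $\overline\Omega$ is joined
to $\partial\Omega$ by a shortest geodesic, which ends orthogonally at a
regular point. Along such a geodesic the Jacobian $j(s)$ of the normal
exponential map satisfies $j(0)=1$, $j'(0)=H$, and
$(\log j)''\leq-\Ric<-m$. Hence
$$1-v\leq\Per(\Omega)\int_0^\infty e^{Hs-ms^2/2}ds
\leq\Per(\Omega)\sqrt{2\pi/m}\;e^{30}.$$
The two estimates imply $1-v\leq2\sqrt{2\pi}\,e^{-3}<1/2$, a contradiction.

The last assertion follows from $\sin^{2n}r\leq e^{-n\cos^2r}$.
\end{proof}

\end{document}
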